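\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbf R}
\newcommand{\T}{\mathbf T}
\newcommand{\Z}{\mathbf Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\newcommand{\Ll}{\Lambda_\lambda}
\newcommand{\hh}{\mathsf h}
\newcommand{\bb}{\mathsf b}
\newcommand{\cc}{\mathsf c}
\newcommand{\pp}{\mathsf p}
\newcommand{\one}{\mathbf 1}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Div}{div}
\numberwithin{equation}{section}
\setlist[enumerate]{wide,labelindent=0cm,label=\textnormal{(\arabic*)},itemsep=3pt}

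\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\title[Non-equilibrium fluctuations at fixed density]{Non-equilibrium fluctuations for a stochastic hard-sphere gas at fixed density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study particles that fly freely in a three-dimensional periodic box and undergo random hard-sphere collisions of finite range. The density is large but fixed as the box grows, and so is the collision rule. Starting from a local Maxwellian state in the incompressible scaling, we first determine the law of the whole configuration at diffusive times, up to an error that vanishes in total variation. It is a local equilibrium multiplied by an explicit Gaussian factor, which carries the long-range correlations. We then deduce that the fluctuations of velocity and temperature along any smooth solution of the incompressible Navier--Stokes--Fourier system converge to the linearized Landau--Lifshitz equations.
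\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The equations of fluid mechanics are expected to be the law of large numbers for a system of colliding particles. The fluctuating hydrodynamics of Landau and Lifshitz \cite{LL} is the conjectured central limit theorem. Away from equilibrium it predicts correlations that extend over the whole sample \cite{KCD}. Deriving this theory from a particle model whose density stays fixed in the limit is a classical problem, for which we refer to the books \cite{Spohn,KL}. We solve it here, in the incompressible regime, for a gas with free flight and random elastic collisions.

The gas is defined in Section~\ref{sec:gas} and the limit equations in Section~\ref{sec:fluid}. The results are stated in Section~\ref{sec:results}.

\subsection{The stochastic hard-sphere gas}\label{sec:gas}

Let $\T=(\R/2\pi\Z)^3$ and $\T_\eps=\eps^{-1}\T$. A configuration $\eta$ is a finite set of points $z_i=(x_i,v_i)\in\T_\eps\times\R^3$. We fix a density $\rho>0$ and a bounded radial function $\phi\ge0$, supported in the unit ball, with $\int\phi>0$. The gas is the Markov process with generator
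\begin{equation}\label{eq:gen}
\mathcal LF=\sum_i v_i\cdot\nabla_{x_i}F+\frac1\rho\sum_{i<j}\phi(x_i-x_j)\int_{\mathbf S^2}|(v_i-v_j)\cdot\omega|\,\big[F(\eta^{ij\omega})-F(\eta)\big]\dd\omega .
\end{equation}
Here $\eta^{ij\omega}$ is obtained by replacing $v_i,v_j$ with
\[
v_i'=v_i-((v_i-v_j)\cdot\omega)\omega,\qquad v_j'=v_j+((v_i-v_j)\cdot\omega)\omega .
\]
Models of this kind underlie Monte Carlo simulations of gases, and were studied in \cite{LP}. Mass, momentum and energy are conserved, so there is no explosion. Velocities are unbounded and no noise acts on the positions. The parameter $\eps$ enters only through the size of the box.

Set $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $\mathrm d\mu=M(v)\dd x\dd v$. The Poisson measure $\pi$ of intensity $\rho\mu$ is invariant. Given smooth $u_0,\theta_0$ on $\T$ with $\Div u_0=0$, we start the gas from the Poisson measure whose intensity is the local Maxwellian with
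\begin{equation}\label{eq:data}
\text{density }\rho(1-\eps\theta_0(\eps x)),\qquad\text{velocity }\eps u_0(\eps x),\qquad\text{temperature }1+\eps\theta_0(\eps x).
\end{equation}
We denote by $\mathbf P^\eps_t$ its law at time $t/\eps^2$.

\subsection{The Navier--Stokes--Fourier system and its fluctuations}\label{sec:fluid}

The expected macroscopic equations are
\begin{equation}\label{eq:NSF}
\partial_tu+u\cdot\nabla u+\nabla p=\nu_1\Delta u,\qquad\Div u=0,\qquad\partial_t\theta+u\cdot\nabla\theta=\nu_2\Delta\theta .
\end{equation}
Let $P$ be the orthogonal projection of $L^2(M\dd v)$ onto the span of $1,v,|v|^2$, and let $P^\perp=1-P$. A \emph{profile} is a function $H\in L^2(\T\times\R^3,M\dd x\dd v)$ with $PH=H$. We identify $(u,\theta)$ with the profile $H=u\cdot v+\theta(|v|^2-5)/2$. The real profiles of this form with $\Div u=0$ form a Hilbert space $\HH$. With $\mathcal D(u,\theta)=(\nu_1\Delta u,\nu_2\Delta\theta)$, the system \eqref{eq:NSF} reads
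\begin{equation}\label{eq:NSFw}
\partial_t\la H,\varphi\ra=\la\mathcal DH,\varphi\ra+\tfrac12\la H^2,v\cdot\nabla\varphi\ra\qquad\text{for all smooth }\varphi\in\HH .
\end{equation}
Its linearization along a smooth solution is given by $\la\mathcal A_tZ,\varphi\ra=\la\mathcal DZ,\varphi\ra+\la H_tZ,v\cdot\nabla\varphi\ra$. The linearized Landau--Lifshitz equation is
\begin{equation}\label{eq:LL}
\mathrm dY_t=\mathcal A_tY_t\dd t+\sqrt{-2\mathcal D}\dd\mathcal W_t ,
\end{equation}
where $\mathcal W$ is a cylindrical Wiener process on $\HH$. In components $Y=(\tilde u,\tilde\theta)$, with $\Div\tilde u=0$ and independent space-time white noises $\dot{\mathcal W}_1,\dot{\mathcal W}_2$, this is
\begin{align*}
\partial_t\tilde u+u\cdot\nabla\tilde u+\tilde u\cdot\nabla u+\nabla\tilde p&=\nu_1\Delta\tilde u+\sqrt{2\nu_1}\,\Div\dot{\mathcal W}_1,\\
\partial_t\tilde\theta+u\cdot\nabla\tilde\theta+\tilde u\cdot\nabla\theta&=\nu_2\Delta\tilde\theta+\sqrt{4\nu_2/5}\,\Div\dot{\mathcal W}_2 .
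\end{align*}
It has a unique distribution-valued solution, obtained by testing with the backward flow of $\mathcal A_t^*$.

Let $\gamma_{Z,c}$ be the Gaussian law with mean $Z$ and covariance $1+c$ on $\HH$, and let $\gamma=\gamma_{0,0}$ be the white noise. If $Y_0$ has law $\gamma_{Z_0,c_0}$, then $Y_t$ has law $\gamma_{Z_t,c_t}$, where
\begin{equation}\label{eq:cov}
\partial_tZ=\mathcal A_tZ,\qquad
\partial_tc(\varphi,\varphi')=c(\mathcal A_t^*\varphi,\varphi')+c(\varphi,\mathcal A_t^*\varphi')-\la v\cdot\nabla H_t,\varphi\varphi'\ra .
\end{equation}
The same duality gives uniqueness of weak solutions of \eqref{eq:cov}.

\section{Main results}\label{sec:results}

We first describe the law $\mathbf P^\eps_t$ (Theorem~\ref{theo:law}), and then the fluctuation fields (Theorem~\ref{theo:fluct}). Both statements use the following notation.

For a smooth real profile $H$, let $\Psi_\eps[H]$ be the Poisson measure with intensity
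\[
\rho\max\big(1+\eps H(\eps x,v),\,1-\sqrt\eps\big)\,\mu .
\]
Let $(H^\eps)$ be a family of such profiles converging in $C^\infty$. The associated fluctuation field is
\[
Y^\eps(\varphi)=\frac{\eps^{3/2}}{\sqrt\rho}\Big(\sum_i\varphi(\eps x_i,v_i)-\mathbf E_{\Psi_\eps[H^\eps]}\sum_i\varphi(\eps x_i,v_i)\Big),\qquad\varphi\in\HH\text{ smooth}.
\]
Under $\Psi_\eps[H^\eps]$ it converges to $\gamma$, in law and with all moments. A \emph{cylinder function} is a bounded continuous function of finitely many Fourier coordinates of the field. For signed measures $\mathsf m^\eps$ on configurations and $\Xi\in L^1(\gamma)$, we write $\mathsf m^\eps\simeq(H^\eps,\Xi)$ if
\begin{equation}\label{eq:simeq}
\limsup_{\eps\to0}\big\|\mathsf m^\eps-\Xi'(Y^\eps)\,\Psi_\eps[H^\eps]\big\|_{\rm TV}\le\|\Xi-\Xi'\|_{L^1(\gamma)}\quad\text{for all cylinder functions }\Xi' .
\end{equation}
Since $\|\Xi'(Y^\eps)\Psi_\eps[H^\eps]\|_{\rm TV}\to\|\Xi'\|_{L^1(\gamma)}$, it suffices that the left side tend to zero along one sequence $\Xi'\to\Xi$. The relation is therefore linear in $(\mathsf m^\eps,\Xi)$.

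The total variation distance between Poisson measures is controlled by the Hellinger distance between their intensities. Hence the relation is unchanged if $H^\eps$ is modified by $o(\sqrt\eps)$ in $L^2$, and \eqref{eq:data} gives $\mathbf P^\eps_0\simeq(H_0,1)$.

\subsection{Asymptotics of the law}

\begin{theo}[Law of the gas]\label{theo:law}
There is $\rho_0=\rho_0(\phi)$ such that, for every $\rho\ge\rho_0$, there are $\nu_1,\nu_2>0$ depending only on $\rho$ and $\phi$ with the following property. Let $H$ be any smooth solution of \eqref{eq:NSF} on $[0,T]$, and start the gas from \eqref{eq:data}. Let $c_t$ solve \eqref{eq:cov} with $c_0=0$. Then for every $t\in[0,T]$ the law $\gamma_{0,c_t}$ has a density with respect to $\gamma$, and there are deterministic profiles $H^\eps_t\in\HH$, converging to $H_t$ in $C^\infty$, such that
\[
\mathbf P^\eps_t\simeq\Big(H^\eps_t,\ \frac{\mathrm d\gamma_{0,c_t}}{\mathrm d\gamma}\Big).
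\]
\end{theo}

In particular, events whose probability vanishes under $\Psi_\eps[H^\eps_t]$ have vanishing probability under $\mathbf P^\eps_t$. Chebyshev's inequality under the Poisson measure thus gives the law of large numbers.

\begin{cor}[Hydrodynamic limit]\label{cor:lln}
For every continuous $\varphi(x,v)$ of polynomial growth, in $\mathbf P^\eps_t$-probability,
\[
\frac1\eps\Big(\frac{\eps^3}\rho\sum_i\varphi(\eps x_i,v_i)-\la1,\varphi\ra\Big)\longrightarrow\la H_t,\varphi\ra .
\]
\end{cor}

\subsection{Non-equilibrium fluctuations}

\begin{theo}[Landau--Lifshitz limit]\label{theo:fluct}
In the setting of Theorem~\ref{theo:law}, let $Y^\eps_t$ be the fluctuation field associated with $H^\eps_t$, evaluated on the configuration at time $t/\eps^2$. The finite-dimensional distributions of $(Y^\eps_t(\varphi))$, for $t\in[0,T]$ and smooth $\varphi\in\HH$, converge to those of the solution of \eqref{eq:LL} with initial law $\gamma$.
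\end{theo}

\begin{rem}
\begin{enumerate}[label=(\roman*)]
\item The threshold $\rho_0$ depends neither on $\eps$ nor on the flow, which may be arbitrarily large. The mean free path and the collision range are both of order $N^{-1/3}$ times the size of the box, where $N$ is the number of particles. No kinetic limit is taken, and $\nu_1,\nu_2$ are given by a many-body cell problem, see \eqref{eq:nu}.
\item The fields are centred at $H_t^\eps$, and we prove no rate for $H^\eps_t\to H_t$. The non-analytic corrections to hydrodynamics predicted in \cite{ED} suggest that $H^\eps_t-H_t$ is of order $\sqrt\eps$, which is the size of the fluctuations.
\item We do not treat $\rho<\rho_0$, deterministic collisions, or tightness in path space.
\end{enumerate}
\end{rem}

Let us compare these results with earlier work. At fixed density, Olla, Varadhan and Yau \cite{OVY} derived the Euler equations from Hamiltonian particles with conservative noise and a modified kinetic energy. For Hamiltonian particles the incompressible Navier--Stokes limit was obtained formally in \cite{EM}. It was proved for lattice gases, which have finitely many velocities and random spatial jumps, by Esposito, Marra and Yau \cite{EMY} and by Quastel and Yau \cite{QY}; see also \cite{LY,BL}. The fluctuations of such lattice gases were identified at equilibrium by Benois, Esposito and Marra \cite{BEM}. Out of equilibrium, fluctuation theorems for models with one conservation law include those of Chang and Yau \cite{CY} in dimension one, and of Jara and Menezes \cite{JM} for weakly asymmetric exclusion in dimension at most three.

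A second line of work passes through the Boltzmann equation. Lachowicz and Pulvirenti \cite{LP} obtained the Euler equations from random collisions in this way. For deterministic hard spheres, Deng, Hani and Ma \cite{DHM} derived \eqref{eq:NSF} when the inverse Knudsen number is at most a power of $\log\log N$. Bodineau, Gallagher, Saint-Raymond and Simonella obtained the fluctuating Boltzmann equation for short times \cite{BGSS1} and the fluctuating Stokes--Fourier equations at equilibrium \cite{BGSS2}. The difference between this regime and that of fixed density is discussed in \cite{PS2}. We know of no earlier derivation of \eqref{eq:LL} along a non-trivial flow from a particle system at fixed density, on a lattice or in the continuum.

We now outline the proof. We construct an approximate solution of the forward equation of the whole gas, with an error that is small in $L^1$. Since the evolution contracts $L^1$, no a priori estimate on the true law is needed, and in particular none on large velocities. The approximate solution is written in the Fock space of $\pi$, as a Wick exponential of long-wavelength correlations times a small correction. It is related to the correlation errors of \cite{DP,PS1} and to the pair-excitation ansatz for Bose gases \cite{GMM}.

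The correlations solve a nonlinear equation with the structure of a Boltzmann equation near equilibrium. We solve it by the scheme of Cao and Carrapatoso \cite{CC}: a hypocoercive estimate for each Fourier mode, integrated in time and with the source in the dual of the dissipation norm, followed by a contraction in the $\ell^1$ Fourier norms of \cite{DLSS}.

Two linear estimates make this possible for the many-body generator. The first is a hypocoercive inequality in Fock space (Proposition~\ref{prop:hypo}). It combines Kawashima's compensating function \cite{Kaw}, an interaction functional of Glimm--Bony type \cite{Glimm,Bony} and Hardy's inequality. As in \cite{LY}, it is used with polynomial weights in the degree. The second (Proposition~\ref{prop:lin}) shows that each additional long-wavelength variable in a correlation gains the square root of its frequency. This leaves the pair correlation as the only one of order one.

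\subsection{Organization of the paper}
Section~\ref{sec:lin} contains the linear estimates. The equation for the correlations is solved in Section~\ref{sec:nonlin}, and compared with the particle dynamics in Section~\ref{sec:approx}. In Section~\ref{sec:limit} we identify its limit and prove the two theorems.

\section{The generator in Fock space}\label{sec:lin}

\subsection{Fock representation}

Set $g=\rho^{-1/2}$ and $\mathfrak h=L^2(\mu)$. The chaos expansion \cite[Chapters 12 and 18]{LaPe} identifies $L^2(\pi)$ with the space $\FF$ of sequences of symmetric kernels $F_n\in\mathfrak h^{\otimes n}$, with $\|F\|^2=\sum_n\|F_n\|^2$. We call the variables of a kernel its \emph{legs}, and $n$ its \emph{degree}. The Fourier variable of $x_i$ is $\xi_i\in\eps\Z^3$. For an operator $B$ on $\mathfrak h$, we write $B_i$ for its action on leg $i$, and set $\dG(B)=\sum_iB_i$ and $\NN=\dG(1)$.

The annihilation operator and the Wick product are
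\[
(a(z)F)_{n-1}=\sqrt n\,F_n(z,\cdot),\qquad F_n\diamond G_l=\tbinom{n+l}n^{1/2}\,\mathrm{Sym}(F_n\otimes G_l).
\]
The operator $a(z)$ is a derivation for $\diamond$, and creation operators commute with Wick multiplication. In terms of configurations,
\begin{equation}\label{eq:dict}
F(\eta\cup\{z\})=(1+ga(z))F(\eta),\qquad e^{\diamond h}=e^{-g^{-1}\int h\dd\mu}\prod_i(1+gh(z_i))\quad(h\in\mathfrak h).
\end{equation}

Let $\mathfrak k$ be the $L^2$ space of the measure $\frac14\phi(x_1-x_2)|(v_1-v_2)\cdot\omega|\dd\mu(z_1)\dd\mu(z_2)\dd\omega$, which is invariant under collisions. Define operators with values in $\mathfrak k$ by
\[
d_2f=f(z_1',z_2')-f(z_1,z_2),\qquad d_1f=d_2(f\otimes1+1\otimes f).
\]
Put $D_1=d_1a$ and $D_2=d_2a^2$, with values in $\mathfrak k\otimes\FF$. By \eqref{eq:dict} and the Mecke formula \cite[Chapter 4]{LaPe}, the Dirichlet form of \eqref{eq:gen} is $\|(D_1+gD_2)F\|^2$. Densities with respect to $\pi$ therefore evolve by $\partial_tf=\KK f$, where
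\[
\KK=-A-D^*D,\qquad A=\dG(v\cdot\nabla_x),\qquad D=D_1+gD_2 .
\]
Write $aF\diamond aG$ for the function $(z_1,z_2)\mapsto a(z_1)F\diamond a(z_2)G$. Then
\begin{equation}\label{eq:leibniz}
\begin{gathered}
\KK(F\diamond G)=\KK F\diamond G+F\diamond\KK G+2Q(F,G),\\
Q(F,G)=-\tfrac g2D^*d_2(aF\diamond aG+aG\diamond aF).
\end{gathered}
\end{equation}

We use the parameters
\[
m=96,\quad L=2m+2,\quad\kappa_1=\eps^{1/32},\quad\kappa_2=\eps^{1/8},\quad n_0=\lfloor\eps^{-\delta_0}\rfloor,\quad s_0=6/\delta_0,\quad\lambda=K\eps^2 .
\]
Finitely many factors $n_0^C$ will occur, with exponents depending only on $m$. We fix $\delta_0>0$ so small that each of them is at most $\eps^{-1/100}$. Next $g$ is chosen small depending on $\phi$, then $K\ge1$ large depending on the flow, and finally $\eps\to0$. Constants in $\lesssim$ do not depend on $\eps$ or $K$. In Sections~\ref{sec:few} and~\ref{sec:hypo} they do not depend on $g$ either. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $\eps\to0$ with all else fixed.

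Let $\alpha(\xi)=\min(1,|\xi|)$ for $\xi\ne0$, and $\alpha(0)=\eps/n_0$. Dissipation is measured by
\[
r=\big(P^\perp\la v\ra P^\perp+\alpha(\xi)^2P\big)^{1/2},\qquad\Lambda=\dG(r^2),\qquad\Ll=\lambda+\Lambda .
\]
The operators $r_i$ commute, so inequalities between functions of them can be checked as for numbers. A leg is \emph{high} if $|\xi_i|>\kappa_1$. It is \emph{soft} if $r_i\le\kappa_2$, that is, if it lies in $\Ran P$ and $|\xi_i|\le\kappa_2$. We write $\hh_i=\one_{|\xi_i|>\kappa_1}$, and $\NN_h,\NN_s$ for the numbers of high and soft legs. Finally, $\Pi$ is the projection onto $\NN=\NN_s=1$.

\subsection{One-body and two-body estimates}\label{sec:few}

Let $\mathsf L(\xi)=-iv\cdot\xi-d_1^*d_1$ be the one-body part of $\KK$ at frequency $\xi$.

\begin{lem}\label{lem:one}
\begin{enumerate}
\item $\|\la v\ra^{1/2}P^\perp f\|\lesssim\|d_1f\|\lesssim\|rf\|$.
\item There are Hermitian operators $B(\xi)$ on $L^2(M\dd v)$, with $B(0)=0$ and $\|\la v\ra B(\xi)\|\lesssim\alpha^2/|\xi|$, such that for $\xi\neq0$
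\[
\re\la iv\cdot\xi f,B(\xi)f\ra\ge\alpha^2\big(\|Pf\|^2-C\|P^\perp f\|^2\big).
\]
\item For $|\xi|\le\kappa_1$ there are $T(\xi):L^2(M\dd v)\to\Ran P$ and operators $\mathsf L'(\xi)$ on $\Ran P$ with
\[
T\mathsf L=\mathsf L'T,\qquad-\re\mathsf L'\gtrsim|\xi|^2,\qquad\|(T-P)\la v\ra^{1/2}\|\lesssim|\xi| .
\]
In particular $\|rT^*\|\lesssim\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\Delta_jf=f(v_j')-f(v_j)$. At frequency $\xi$, the quantity $\|d_1f\|^2$ is a constant multiple of
\[
(\hat\phi(0)+\hat\phi(\xi))\|\Delta_1f+\Delta_2f\|^2+(\hat\phi(0)-\hat\phi(\xi))\|\Delta_1f-\Delta_2f\|^2,
\]
with norms taken for the measure $|(v_1-v_2)\cdot\omega|M(v_1)M(v_2)$. The first coefficient is bounded below, and the second is nonnegative and $\lesssim\alpha^2$. The first squared norm is the Dirichlet form of the linearized hard-sphere operator, which is comparable to $\|\la v\ra^{1/2}P^\perp f\|^2$ \cite[Chapter 7]{CIP}.

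(2) This is the construction of \cite{Kaw}. Let $e=\xi/|\xi|$, $J=P^\perp(v\cdot e)P$ and
\[
B_0f=iC_0(J-J^*)f+i\la f,1\ra\,v\cdot e-i\la f,v\cdot e\ra .
\]
For $f=\varrho+u\cdot v+\theta(|v|^2-3)/2$ we have $\|Jf\|^2\gtrsim|u|^2+|\theta|^2$ and
\[
\re\la iv\cdot ef,B_0f\ra=C_0\|Jf\|^2+\re\bar\varrho(\varrho+\theta)-|u\cdot e|^2 .
\]
For large $C_0$ this bounded form is positive definite on $\Ran P$. Take for $B$ a large multiple of $\alpha^2|\xi|^{-1}B_0$.

(3) The difference $\mathsf L(\xi)-\mathsf L(0)$ is $O(|\xi|)$ from $L^2(\la v\ra M)$ to $L^2(\la v\ra^{-1}M)$. On a small circle around zero, the resolvent of $\mathsf L(0)$ is bounded in the opposite direction. As in \cite{EP}, the Riesz projection $P(\xi)$ therefore satisfies $\|\la v\ra^{1/2}(P(\xi)-P)\la v\ra^{1/2}\|\lesssim|\xi|$. By (1) and (2), $-\re\la\mathsf Lf,(1+\delta B)f\ra\gtrsim|\xi|^2\|f\|^2$ for a small fixed $\delta$. Equip $\Ran P(\xi)$ with the scalar product $\la\cdot,(1+\delta B)\cdot\ra$. Let $T$ be $P(\xi)$ followed by the unitary part of $P:\Ran P(\xi)\to\Ran P$.
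\end{proof}

For a pair of legs write $y=x_1-x_2$ and $w=v_1-v_2$, and define
\[
\cc=|w|^{1/2}\one_{|y|\le1},\qquad\mathcal O=\{|y|\le2n_0,\ \mathrm{dist}(0,y+\R w)\le1\}.
\]
Then $\|d_2f\|\lesssim\|\cc f\|$. For $\kappa\in[\eps,\kappa_2]$ we introduce the low-frequency weights
\[
\vartheta(r)=\frac{\kappa^{1/2}}{\kappa+r},\qquad\vartheta_0(r)=\vartheta(r)\one_{r\le\kappa_1}.
\]
All estimates will be uniform in $\kappa$. Note that $\vartheta(\kappa_1)\le\eps^{1/32}$ and that, since $\eps\le\kappa$,
\begin{equation}\label{eq:swap}
(\eps+r)\,\vartheta(r)\le(\eps+r+r')\,\vartheta(r')\qquad\text{for all }r,r'\ge0 .
\end{equation}

\begin{lem}\label{lem:two}
The following bounds hold on $\mathfrak h\otimes\mathfrak h$.
\begin{enumerate}
\item $\|(\la v_1\ra+\la v_2\ra)^{1/2}\one_{\mathcal O}f\|\lesssim\|(r_1+r_2)f\|$.
\item $\|\cc(1-\hh_1)f\|\lesssim\kappa_1^{1/2}\|(r_1+r_2)f\|$.
\item If $S(\xi)$ vanishes for $|\xi|>\kappa_1$ and $\|\la v\ra^{1/2}S(\xi)\|\lesssim\vartheta(\alpha(\xi))$, then $\|\cc S_1f\|\lesssim\|(\eps+r_2)f\|$.
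\end{enumerate}
\end{lem}

\begin{proof}
For $f-P_1P_2f$, the bound (1) holds without the indicator. For $P_1P_2f$ we first integrate in the velocities. Given $y$, the direction of $w$ is confined to a solid angle $O(\la y\ra^{-2})$, and under $M(v_1)M(v_2)$ it is uniform and independent of $|v_1|^2+|v_2|^2$. It remains to see that
\[
\|\la y\ra^{-1}\one_{|y|\le2n_0}f\|\lesssim\|\alpha(\xi_1)f\| .
\]
This is trivial for $|\xi_1|\ge1$. For $0<|\xi_1|<1$ it is Hardy's inequality for functions of mean zero. For $\xi_1=0$ it follows from $\eps^3n_0\le\alpha(0)^2$.

For a scalar multiplier $\sigma$, the Cauchy--Schwarz inequality at fixed $\xi_1+\xi_2$ gives
\[
\|\one_{|y|\le1}\sigma(\xi_1,\xi_2)f\|^2\lesssim\sup_{\xi'}\eps^3\sum_{\xi\in\eps\Z^3}|\sigma(\xi,\xi'-\xi)|^2\,\|f\|^2 .
\]
For (2), take $\sigma=\one_{|\xi_1|\le\kappa_1}/\alpha(\xi_1)$ and use $\alpha(\xi_1)^2(\la v_1\ra+\la v_2\ra)\lesssim r_1^2+r_2^2$. For (3), take $\sigma=\vartheta_0(\alpha(\xi_1))/(\eps+\alpha(\xi_2))$ and use $\alpha^2\la v\ra\lesssim r^2$. In this case the sum is at most a multiple of
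\[
\int_{|\xi|\le1}\kappa(\kappa+|\xi|)^{-2}\big(1+|\xi'-\xi|^{-2}\big)\dd\xi\lesssim1 .\qedhere
\]
\end{proof}

\subsection{Hypocoercivity}\label{sec:hypo}

Let $\|F\|_{\rm c}^2=\sum_{i\ne j}\|\cc_{ij}\hh_i\hh_jF\|^2$. By Lemmas~\ref{lem:one} and~\ref{lem:two} we always have $\|DF\|\lesssim\|\NN^{1/2}\Lambda^{1/2}F\|$. In degree at most $n_0$ we also have
\begin{equation}\label{eq:contact}
\|F\|_{\rm c}\lesssim\|\NN_h^{1/2}\Lambda^{1/2}F\|,\qquad\|D_2F\|\lesssim\|F\|_{\rm c}+n_0^C\kappa_1^{1/2}\|\Lambda^{1/2}F\| .
\end{equation}
Set $q=(1+\NN_h+g^2\NN_h^2)^{-1/2}$ and
\[
E_1(F)=\|q\Lambda^{1/2}F\|,\quad E_2(F)=g\|qF\|_{\rm c},\quad E(F)^2=\lambda\|F\|^2+\|DF\|^2+E_1(F)^2+E_2(F)^2 .
\]
The loss $q$ involves only the high legs. This will be essential in Section~\ref{sec:IR}.

\begin{prop}\label{prop:hypo}
For small $g$ and $\eps$ there is a Hermitian operator $\Theta$ on $\{\NN\le n_0\}$, preserving the degree, with $\|\Theta\|\le\frac12$ and $E_1(\Theta F)\lesssim E_1(F)$, for which the following holds. If $w=(1+g^2\NN)^\sigma$ with $0\le\sigma\le s_0+2L$, then
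\[
\re\la w(\lambda-\KK)w^{-1}F,(1+\Theta)F\ra\gtrsim E(F)^2,\qquad\|wDw^{-1}F\|\lesssim E(F).
\]
\end{prop}

The transport term is understood as $\frac12\la F,[\Theta,A]F\ra$, which is defined whenever $\Lambda^{1/2}F\in\FF$.

\begin{proof}
\emph{Step 1: The multipliers.} Let $\beta(z_1,z_2)\in[0,2]$ be the length of the part of the ray $y+\R_+(v_1-v_2)$ inside the unit ball, multiplied by a cutoff in $|y|/n_0$. The cutoff is smooth, equal to one on $[0,1]$ and to zero beyond $2$. Then $\beta$ is supported in $\mathcal O$, and
\begin{equation}\label{eq:glimm}
\big|(v_1-v_2)\cdot\nabla_y\beta+\cc^2\big|\lesssim n_0^{-1}|v_1-v_2|\,\one_{\mathcal O}.
\end{equation}
With $\tilde\beta_{ij}=\hh_i\hh_j\beta_{ij}\hh_i\hh_j$, define
\[
\mathbf B_1=\dG(B),\qquad\mathbf B_2=\sum_{i\ne j}\tilde\beta_{ij},\qquad\Theta_1=q^2\mathbf B_1,\qquad\Theta_2=g^2q^2\mathbf B_2 .
\]
These operators commute with $\NN$ and $\NN_h$. On $\{\NN_h=p\}$ we have $\|\mathbf B_1\|\lesssim p+n_0\kappa_1\le p+1$ and $\|\mathbf B_2\|\le2p^2$. Hence $\|\Theta_l\|\lesssim1$ for $l=1,2$.

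\smallskip\noindent\emph{Step 2: Commutators with the collisions.} Let $F$ have degree $n$ and $\NN_h=p$. In a commutator with $D$, only the terms that touch an annihilated leg survive. Lemmas~\ref{lem:one} and~\ref{lem:two} give
\[
\|[D_1,\mathbf B_1]F\|\lesssim\|\Lambda^{1/2}F\|,\qquad\|[D_2,\mathbf B_1]F\|\lesssim(1+p)^{1/2}\|\Lambda^{1/2}F\| .
\]
Next, $[D_1,\mathbf B_2]F=2\sqrt n\,d_1\sum_{j\ge2}\tilde\beta_{1j}F$. At given frequencies at most $p$ terms of this sum are nonzero. By Lemma~\ref{lem:two}(1),
\[
\|[D_1,\mathbf B_2]F\|^2\lesssim np\sum_{j\ge2}\|(r_1+r_j)\hh_1\hh_jF\|^2\lesssim p^2\|\Lambda^{1/2}F\|^2 .
\]
Finally,
\[
\|[D_2,\mathbf B_2]F\|\lesssim n\|\cc_{12}\tilde\beta_{12}F\|+n\Big\|\cc_{12}\sum_{j\ge3}\tilde\beta_{1j}F\Big\| .
\]
By Lemma~\ref{lem:two}(1)--(2), deleting the projections $\hh_1,\hh_2$ standing to the left of $\beta$ costs at most $n_0^C\kappa_1^{1/2}\|\Lambda^{1/2}F\|$. Now $\cc_{12}$ commutes with $\beta_{12}$ and with $\sum_{j\ge3}\hh_j\beta_{1j}\hh_j$, whose norms are at most $2$ and $2p$ here. Using Lemma~\ref{lem:two}(2) again, we get
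\[
\|[D_2,\mathbf B_2]F\|\lesssim(1+p)\|F\|_{\rm c}+\|\Lambda^{1/2}F\| .
\]

The operator $D$ lowers $p$ by at most two, and this changes $q^2$ by at most $Cq^2/(1+p)$. Moreover $\|DF\|\lesssim\|\Lambda^{1/2}F\|+g\|F\|_{\rm c}$, and both $q(1+p)^{1/2}$ and $gq(1+p)$ are bounded. Summing over the almost orthogonal sectors $(n,p)$, we obtain for all $F$
\begin{equation}\label{eq:DTheta}
\|D\Theta_lF\|\lesssim\|DF\|+E_1(F)+E_2(F).
\end{equation}
The bounds on $[D_1,\mathbf B_l]$ also hold with $r$ in place of $d_1$. Since $\|raF\|=\|\Lambda^{1/2}F\|$, this gives $E_1(\Theta_lF)\lesssim E_1(F)$.

\smallskip\noindent\emph{Step 3: Commutators with the transport.} By Lemma~\ref{lem:one}(1) and \eqref{eq:contact},
\[
\la qF,\dG(r^2P^\perp)qF\ra\lesssim\|qD_1F\|^2\lesssim\|DF\|^2+E_2^2+o(1)E_1^2 .
\]
Together with Lemma~\ref{lem:one}(2) and $n_0\alpha(0)^2\le\lambda$, this yields
\[
\re\la AF,\Theta_1F\ra\ge\tfrac34E_1^2-C_1\big(\lambda\|F\|^2+\|DF\|^2+E_2^2\big).
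\]
The projections $\hh_i$ commute with $A$. Hence \eqref{eq:glimm} and Lemma~\ref{lem:two}(1) give
\[
\re\la AF,\Theta_2F\ra\ge\tfrac12E_2^2-Cg^2E_1^2 .
\]
Take $\Theta=\delta(\Theta_1+(2C_1+1)\Theta_2)$. For small $g$, these bounds and \eqref{eq:DTheta} show that
\[
\re\la(\lambda-\KK)F,(1+\Theta)F\ra\ge(1-C\delta)\big(\lambda\|F\|^2+\|DF\|^2\big)+\tfrac\delta2(E_1^2+E_2^2)-C\delta\|DF\|(E_1+E_2).
\]
A small $\delta$, independent of $g$, proves the case $\sigma=0$.

\smallskip\noindent\emph{Step 4: Weights.} We have $\la wD^*Dw^{-1}F,F'\ra=\la(D+R_+)F,(D+R_-)F'\ra$, where
\[
R_\pm=D_1\big[(w(\NN+1)/w(\NN))^{\pm1}-1\big],\qquad D+R_+=w(\NN+2)Dw^{-1}.
\]
Since $g^2/(1+g^2\NN)\lesssim gq$, we have $\|R_\pm F\|\lesssim gE_1(F)$. These terms are absorbed when $g$ is small.
\end{proof}

\subsection{Low-frequency estimates}\label{sec:IR}

On kernels of degree $n$ define
\[
W=\max_{\substack{\mathcal I\subsetneq\{1,\dots,n\}\\|\mathcal I|\le m}}\ \prod_{i\in\mathcal I}\vartheta(r_i)\quad(n\ge1),\qquad
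\overline W=\max_{\substack{\mathcal I\subset\{1,\dots,n\}\\|\mathcal I|\le m}}\ \prod_{i\in\mathcal I}\vartheta(r_i)\quad(n\ge0).
\]
The empty product is $1$, so replacing $\vartheta$ with $\vartheta_0$ changes nothing. In $W$, at least one leg carries no weight. We also set
\[
\TT=D^*D+\dG(\mathsf t),\qquad\mathsf t=\one_{|\xi|\le\kappa_2}\big(P\,iv\cdot\xi\,P^\perp+P^\perp iv\cdot\xi\,P\big),
\]
so that $\KK+\TT$ commutes with $\NN$ and $\NN_s$.

\begin{lem}\label{lem:map}
For $b\in\mathfrak k\otimes\FF$ and $F\in\FF$,
\[
\|W\Ll^{-1/2}D^*b\|\lesssim\|(1+\NN)\overline Wb\|,\qquad\|W\Ll^{-1/2}\TT F\|\lesssim\|\NN^2W\Lambda^{1/2}F\| .
\]
The same bounds hold with $W$ and $\overline W$ replaced by $1$.
\end{lem}

\begin{proof}
By \eqref{eq:swap}, the weight of a leg in $\mathcal I$ can be moved to a leg outside $\mathcal I$. This gives
\begin{gather*}
W\Ll^{-1/2}r_1\lesssim\overline W(r_2,\dots,r_n),\\
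W\Ll^{-1/2}\lesssim\overline W(r_3,\dots,r_n)\Big(\frac1{r_1+r_2}+\frac{\vartheta_0(r_1)}{\eps+r_2}+\frac{\vartheta_0(r_2)}{\eps+r_1}\Big).
\end{gather*}
The bound for $D_1^*$ follows from the first line, since $r^{-1}d_1^*$ is bounded. The bound for $D_2^*$ follows from the second line and the adjoints of Lemma~\ref{lem:two}(1),(3).

The weight $\overline W$ of the legs left after an annihilation is at most $W$. Hence $\|\overline WDF\|\lesssim\|\NN^{1/2}W\Lambda^{1/2}F\|$, which settles $D^*D$. As $r^{-1}\mathsf tr^{-1}$ is bounded, $\dG(\mathsf t)=a^*\mathsf ta$ is treated like $D_1^*D_1$. The unweighted case uses only $\mathcal I=\emptyset$.
\end{proof}

Let $\KK_0=\one_{\NN\le n_0}\KK$, acting on $\{1\le\NN\le n_0\}$, and let $I=[0,1/\lambda]$. The following is our main linear estimate.

\begin{prop}\label{prop:lin}
Let $g$ be small enough, depending only on $\phi$, and let $0\le s\le s_0+L$. Whenever the right sides below are finite, the following problems have a unique solution with $\Ll^{1/2}U$ in $L^2(I;\FF)$, respectively in $\FF$.
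\begin{enumerate}
\item The solution of $\partial_tU=\KK_0U+R$ on $I$ satisfies
\[
\|\NN^sW\Ll^{1/2}U\|_{L^2(I)}\lesssim\|\NN^{s+L}WU(0)\|+\|\NN^{s+L}W\Ll^{-1/2}R\|_{L^2(I)} .
\]
\item The solution of $\lambda U=(1-\Pi)(\KK_0U+R)$ satisfies
\[
\|\NN^sW\Ll^{1/2}U\|\lesssim\|\NN^{s+L}W\Ll^{-1/2}R\| .
\]
\end{enumerate}
\end{prop}

\begin{proof}
For fixed $\eps$, the norms $\|F\|+\|DF\|$ and $\|\Ll^{1/2}F\|$ are equivalent on $\{\NN\le n_0\}$. This follows from Lemma~\ref{lem:one}(1) by downward induction on the degree. After a cutoff in all the frequencies, $A$ is skew and bounded from this space to its dual. The Lax--Milgram and Lions theorems and the energy estimate then give solutions, and the cutoff can be removed. Frequency cutoffs commute with $A$, so they also justify uniqueness and the energy identities below.

We first prove (1). Multiplying by $e^{-\lambda t}$, we may replace $\partial_t$ with $\partial_t+\lambda$.

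\smallskip\noindent\emph{Step 1: Tagged legs.} Let $\mathrm w=\vartheta_0(\alpha(\xi))T(\xi)$, so that $\|\mathrm w-\vartheta_0(r)\|\lesssim\kappa^{1/2}$. Put $\bb=\mathrm wa$ and $\bb_0=\vartheta_0(r)a$, and define for $0\le j\le m$
\[
X_j=\one_{\NN\ge1}\bb^jU\in\mathfrak h^{\otimes j}\otimes\FF,\qquad\Lambda_j=\Ll+\sum_{i\le j}\alpha_i^2,\qquad\alpha_i=\alpha(\xi_i).
\]
We call the legs of $\mathfrak h^{\otimes j}$ \emph{tagged}. On this space $\NN,\NN_h,\Lambda,q,D,\KK$ and $\Theta$ act on the factor $\FF$ only. The operator $\bb$ commutes with $D$. Commuting it through $A$ and $D^*$, and using $T\mathsf L=\mathsf L'T$, we obtain in degrees $1\le\NN\le n_0-j$
\begin{multline}\label{eq:tag}
\Big(\partial_t+\lambda-\KK-\sum_{i\le j}\mathsf L_i'\Big)X_j=\bb^jR-g\sum_{i\le j}(\mathrm wd_1^*)_iD_2X_{j-1}\\
-g\sum_{i\le j}\mathsf e_iDX_{j-1}-g\sum_{i<i'\le j}\mathsf e_{ii'}DX_{j-2}.
\end{multline}
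The operators $\mathsf e_i$ and $\mathsf e_{ii'}$ first create a symmetric pair of legs by $2d_2^*$. In $\mathsf e_i$, one of the two is acted on by $\mathrm w$ and becomes the tagged leg $i$, and the other is inserted into $\FF$ by $a^*$. In $\mathsf e_{ii'}$, both are acted on by $\mathrm w$ and become tagged.

Let $w_j=(1+g^2\NN)^{s+1+2(m-j)}$, and let $N_j$ be the $L^2(I)$ norm of $E(w_jX_j)+\|q\Lambda_j^{1/2}w_jX_j\|$. Test \eqref{eq:tag} with $w_j(1+\Theta)w_jX_j$. The operators $\mathsf L_i'$ commute with $1+\Theta\ge\frac12$, so Proposition~\ref{prop:hypo} and Lemma~\ref{lem:one}(3) give
\begin{equation}\label{eq:Nj}
N_j\le C\|w_jX_j(0)\|+C\big\|w_jq^{-1}\Lambda_j^{-1/2}\one_{\NN\ge1}\big(\text{right side of \eqref{eq:tag}}\big)\big\|_{L^2(I)},
\end{equation}
with $C$ independent of $g$.

\smallskip\noindent\emph{Step 2: The collision terms.} By \eqref{eq:swap}, each tagged leg satisfies
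\begin{equation}\label{eq:swap2}
(\eps+\alpha_i)\vartheta(\alpha_i)\Lambda_j^{-1/2}\le2\vartheta(\Lambda^{1/2}).
\end{equation}
We claim that, in degree at most $n_0$,
\begin{equation}\label{eq:retag}
\|q^{-1}\vartheta(\Lambda^{1/2})\one_{\NN\ge1}b\|\le\|\one_{\NN_h=0}\bb b\|+n_0^C\eps^{1/32}\|b\| .
\end{equation}
Indeed, where some leg has $r_i>\kappa_1$ we use $\vartheta(\kappa_1)\le\eps^{1/32}$ and $q^{-1}\le2n_0$. On the complement, $q=1$ and $\vartheta(\Lambda^{1/2})^2\le\dG(\vartheta_0(r)^2)=\bb_0^*\bb_0$. Replacing $\bb_0$ with $\bb$ costs $C(n_0\kappa)^{1/2}\|b\|$.

Consider the first sum in \eqref{eq:tag}. At frequency $\xi$ we have $\|\mathrm wd_1^*\|\le C\alpha\vartheta(\alpha)$. Apply \eqref{eq:swap2}, and then \eqref{eq:retag} degree by degree with $b=D_2X_{j-1}$, for which $\bb b=D_2X_j$. Only the sectors $\NN_h\le2$ of $X_j$ contribute to $\one_{\NN_h=0}D_2X_j$, so \eqref{eq:contact} bounds its norm by $CE_1(X_j)$. The first sum thus contributes at most
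\[
CgN_j+o(1)N_{j-1}
\]
to \eqref{eq:Nj}, with $C$ independent of $g$. We fix $g$ so small that $CgN_j$ is absorbed. From now on constants may depend on $g$.

Lemma~\ref{lem:two}(3), with $S=\mathrm w^*$, gives $\|\Lambda_j^{-1/2}\mathsf e_ib\|\lesssim\|(1+\NN)^{1/2}b\|$. Since $q^{-1}\lesssim1+\NN$ and $w_j(1+\NN)^{3/2}\lesssim w_{j-1}$, the second sum contributes $\lesssim N_{j-1}$.

In the third sum, write the factor $\mathrm w$ on leg $i'$ as the product of $(\eps+\alpha)\vartheta(\alpha)$, a bounded Fourier multiplier, and $(\eps+r)^{-1}$. Then Lemma~\ref{lem:two}(3), \eqref{eq:swap2} and \eqref{eq:retag} with $b=DX_{j-2}$ bound its contribution by a multiple of $N_{j-1}+N_{j-2}$.

\smallskip\noindent\emph{Step 3: The source.} We show that
\begin{equation}\label{eq:source}
\|\Lambda_j^{-1/2}\one_{\NN\ge1}\bb^jR\|\lesssim\|\NN^{j/2}W\Ll^{-1/2}R\| .
\end{equation}
Take $R$ of degree $n>j$, and split each of its first $j$ legs according to $P+P^\perp$. Let $\mathcal J$ be the set of those in $\Ran P^\perp$. The case $\mathcal J=\emptyset$ is immediate. Otherwise, $\mathrm w$ acts on each leg $i\in\mathcal J$ as a bounded operator times $\alpha_i\vartheta(\alpha_i)/r_i$. Evaluating $\Ll$ on all $n$ legs, we have $\Ll\lesssim(1+\Lambda_j)\prod_{i\in\mathcal J}r_i^2$. Hence \eqref{eq:swap2} and $\alpha\vartheta(\alpha)\le1$ give
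\[
\Lambda_j^{-1/2}\prod_{i\in\mathcal J}\frac{\alpha_i\vartheta(\alpha_i)}{r_i}\prod_{i\le j,\,i\notin\mathcal J}\vartheta(r_i)\lesssim\Ll^{-1/2}(1+\vartheta(r_n))\prod_{i\le j,\,i\notin\mathcal J}\vartheta(r_i)\lesssim\Ll^{-1/2}W .
\]
This proves \eqref{eq:source}. More simply, $\|X_j(0)\|\lesssim\|\NN^{j/2}WU(0)\|$ in each degree. By induction on $j$, all the $N_j$ are bounded by the right side of (1).

\smallskip\noindent\emph{Step 4: Conclusion.} Bounding the maximum in $W$ by a sum, we get
\[
\|\NN^sW\Ll^{1/2}U\|\lesssim\sum_{j\le m}\|\NN^s\Lambda_j^{1/2}\one_{\NN\ge1}\bb_0^jU\| .
\]
Replacing $\bb_0^j$ with $\bb^j$ produces terms containing a factor $\mathrm w-\vartheta_0(r)$. They are at most $n_0^C\kappa^{1/2}$ times the left side, and are absorbed. Since $q^{-1}\lesssim1+\NN$, the remaining sum is controlled by $\sum_jN_j$. This proves (1).

For (2), we have $\Pi U=0$ and $(\lambda-\KK_0)U=R-R_\Pi$, where $R_\Pi=\Pi(\KK U+R)$. By Lemma~\ref{lem:one}(1),
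\begin{equation}\label{eq:RPi}
\|\Ll^{-1/2}R_\Pi\|\lesssim\|P^\perp U_1\|+\|DU\|+\|\Ll^{-1/2}R\| .
\end{equation}
The term $R_\Pi$ has degree one, so it does not appear in \eqref{eq:tag} for $j\ge1$. For $j=0$ it is paired with $\Pi(1+\Theta)F=\delta\Pi BF_1$, where $F=w_0U$. Since $\|\Ll^{1/2}\Pi BF_1\|=o(1)E(F)$, it is absorbed. The rest of the proof is unchanged.
\end{proof}

\section{Well-posedness for the correlation equation}\label{sec:nonlin}

We look for a density of the form $e^{\diamond S}\diamond(1+G)$. By \eqref{eq:leibniz}, as formal series,
\begin{equation}\label{eq:ansatz}
\begin{gathered}
(\KK-\partial_t)\big[e^{\diamond S}\diamond(1+G)\big]=e^{\diamond S}\diamond\RR,\\
\RR=\big[(\KK-\partial_t)S+Q(S,S)\big]\diamond(1+G)+(\KK-\partial_t)G+2Q(S,G).
\end{gathered}
\end{equation}
On $\{1\le\NN\le n_0\}$ define the projections
\[
\Pi_S=\one_{\NN_s=\NN\le m},\qquad\Pi_G=\one_{\NN_s\le m}\one_{\NN_s<\NN\le n_0/2},\qquad\Pi_R=1-\Pi_S-\Pi_G .
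\]
We say that $h\in\Ran\Pi$ \emph{has profile} $H$ if $h(t,x,v)=g^{-1}\eps H(\eps^2t,\eps x,v)$.

Let $h_0\in\Ran\Pi$ be independent of time, with profile $H_0^\eps\in\HH$. Then $P(v\cdot\nabla h_0)=0$, so $\KK h_0=-\TT h_0$. To an unknown $U$ we associate $S=h_0+\Pi_SU$, $G=\Pi_GU$ and
\begin{align*}
V&=(1-\Pi_S)\big(\KK h_0+Q(S,S)\big)-2\Pi_SQ(S,G)+[\Pi_S,\TT]U,\\
\mathsf R&=2Q(S,G)+V\diamond G,\qquad\mathsf N(U)=\KK h_0+Q(S,S)+\mathsf R .
\end{align*}
Note that $V$ has degree at most $2m$. The \emph{correlation equation} is
\begin{equation}\label{eq:corr}
\partial_tU=\KK_0U+\mathsf N(U)\ \text{ on }I,\qquad\lambda U(0)=(1-\Pi)\big(\KK_0U(0)+\mathsf N(U(0))\big).
\end{equation}
The second condition prepares the initial correlations so that there is no initial layer. This preparation will be removed in Section~\ref{sec:proofs}.

Since $G$ has a leg that is not soft, $\Pi_S(V\diamond G)=0$. Applying $\Pi_S$ to \eqref{eq:corr}, we find that solutions satisfy $V=(\KK-\partial_t)S+Q(S,S)$. Therefore
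\begin{equation}\label{eq:resid}
\RR=(\partial_t-\KK_0)\Pi_RU=\Pi_R\mathsf N(U)+[\Pi_R,\KK_0]U .
\end{equation}

\subsection{Nonlinear estimates}

Let $F^{[k]}$ be the component of $F$ with total frequency $\sum_i\xi_i=\eps k$, for $k\in\Z^3$. Given a submultiplicative weight $\varpi\ge1$ on $\Z^3$ and an exponent $s\in\{s_0,s_0+L\}$, set
\[
\|F\|_+=\sup_\kappa\sum_k\varpi(k)\|\NN^sW\Ll^{1/2}F^{[k]}\|,\qquad
\|F\|_-=\sup_\kappa\sum_k\varpi(k)\|\NN^{s+L}W\Ll^{-1/2}F^{[k]}\| .
\]
For functions of $t\in I$, each norm inside the sums is replaced by the normalized $H^1$ norm $\big(\lambda\int_I\|\cdot\|^2+\lambda^{-1}\int_I\|\partial_t\cdot\|^2\big)^{1/2}$. This norm controls the supremum in time, and bilinear estimates extend to it. We assume that
\begin{equation}\label{eq:M}
\sum_k\varpi(k)(1+|k|)\|\hat H_0^\eps(k)\|\le\mathsf M .
\end{equation}

\begin{lem}\label{lem:nonlin}
On the ball $\|U\|_+\le\Gamma\sqrt\eps$, with or without time dependence,
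\[
\|\mathsf N(U)\|_-\le\sqrt\eps\,\big(C_{\mathsf M}+C_{\mathsf M,\Gamma}K^{-1/2}+o(1)\big).
\]
The map $\mathsf N$ is Lipschitz in $U$ with constant $C_{\mathsf M,\Gamma}K^{-1/2}+o(1)$, and in $H_0^\eps$ with constant $O(\sqrt\eps)$ for the norm in \eqref{eq:M}. For $\mathsf R$, these three bounds are $o(\sqrt\eps)$, $o(1)$ and $o(\sqrt\eps)$. The constants do not depend on $\varpi$.
\end{lem}

\begin{proof}
By Young's inequality in $k$, it suffices to estimate products of factors with fixed total frequencies, for a fixed $\kappa$. For such an $S\in\Ran\Pi_S$, the quantity $\int\la v\ra\|\overline Wa(x,v)S\|^2M\dd v$ does not depend on $x$. It is therefore $\lesssim\eps^3\|WS\|^2$. Since $\overline W$ is submultiplicative, we get
\begin{equation}\label{eq:product}
\|\overline Wd_2(aS\diamond aF)\|\lesssim\eps^{3/2}\|WS\|\,\|\NN^{m/2}(\NN+\Lambda)^{1/2}WF\| ,
\end{equation}
and the same bound without the weights $W,\overline W$. On $\Ran\Pi_G$ we have $\Lambda\ge\kappa_2^2$. Lemma~\ref{lem:map} thus gives
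\[
\|Q(S,S')\|_-\lesssim\eps^{3/2}\|WS\|\|WS'\|,\qquad\|Q(S,G)\|_-\lesssim n_0^C\eps^{3/2}\kappa_2^{-1}\|WS\|\|G\|_+ .
\]
After summation in $k$, the factor $\|WS\|$ is $\lesssim\eps^{-1/2}\mathsf M+\lambda^{-1/2}\|U\|_+$. Lemma~\ref{lem:map} also gives $\|\KK h_0\|_-\lesssim\sqrt\eps\,\mathsf M$. Since $[\Pi_S,\TT]$ involves only bounded degrees, it gives $\|[\Pi_S,\TT]U\|_-\lesssim\|U\|_+$ as well. Hence $\|V\|_-=O(\sqrt\eps)$.

It remains to estimate $V\diamond G$. We have $\overline W\le W\max(1,(\eps+\max_ir_i)^{-1/2})$. Thus $\overline W\le\kappa_2^{-1/2}W$ on the legs of $G$, and $\overline W\le C_K(1+\Ll^{-1/4})W$ on the legs of $V$. Let $\ell$ be the value of $\Ll$ on the legs of $V$, and $\ell'\ge\kappa_2^2$ the value of $\Lambda$ on the legs of $G$. Then
\[
(\ell+\ell')^{-1/2}(1+\ell^{-1/4})\lesssim\kappa_2^{-1/2}\ell^{-1/2}\le\kappa_2^{-3/2}\ell^{-1/2}(\ell')^{1/2}.
\]
It follows that $\|V\diamond G\|_-\le C_Kn_0^C\kappa_2^{-2}\|V\|_-\|G\|_+$, and $\kappa_2^{-2}\sqrt\eps=\eps^{1/4}$. All these estimates are multilinear in $(h_0,U)$, so they also give the Lipschitz bounds.
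\end{proof}

\subsection{Existence and bounds}

From now on $s=s_0$, unless stated otherwise.

\begin{prop}\label{prop:exist}
Assume that $\sum_k\varpi(k)(1+|k|)^2\|\hat H_0^\eps(k)\|\le\mathsf M$. There are $\Gamma$ and $K_0$, depending on $\mathsf M$ but not on $\varpi$, such that for $K\ge K_0$ and small $\eps$ the problem \eqref{eq:corr} has a real solution with $\|U\|_+\le\Gamma\sqrt\eps$. It does not depend on $\varpi$, and it is Lipschitz in $H_0^\eps$ with constant $O(\sqrt\eps)$.
\end{prop}

\begin{proof}
The operators $\KK_0$ and $\Pi$ preserve the total frequency, so Proposition~\ref{prop:lin} applies to each component. We first use the exponent $s_0+L$ and the weight $(1+|k|)\varpi(k)$. By Proposition~\ref{prop:lin}(2) and Lemma~\ref{lem:nonlin}, for large $K$ the equation for $U(0)$ is a fixed point problem for a contraction on a ball of radius $C_{\mathsf M}\sqrt\eps$.

We return to $s_0$ and $\varpi$. Given $U$ with this initial value, let $\tilde U$ solve $\partial_t\tilde U=\KK_0\tilde U+\mathsf N(U)$ with $\tilde U(0)=U(0)$. Its time derivative solves the differentiated equation, with
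\[
\partial_t\tilde U(0)=\lambda U(0)+R_\Pi,\qquad R_\Pi=\Pi\big(\KK U(0)+\mathsf N(U(0))\big).
\]
We have $\lambda^{-1/2}\|R_\Pi^{[k]}\|\lesssim(1+|k|)\|\Ll^{-1/2}R_\Pi^{[k]}\|$, which is controlled by \eqref{eq:RPi} and the first step. Proposition~\ref{prop:lin}(1), applied to $\tilde U$ and $\partial_t\tilde U$, gives
\[
\|\tilde U\|_+\le C_{\mathsf M}\sqrt\eps+C\|\mathsf N(U)\|_- .
\]
Choosing $\Gamma$ and then $K$ large, Lemma~\ref{lem:nonlin} makes $U\mapsto\tilde U$ a contraction on the ball of radius $\Gamma\sqrt\eps$. The Lipschitz bound follows from the same estimates. Reality and independence of $\varpi$ follow from uniqueness in the balls with $\varpi=1$.
\end{proof}

We write $h=S_1$, and $H^\eps$ for its profile. Consider the part of $S_n$, $n\ge2$, where $\max(\sqrt\lambda,r_1,\dots,r_n)\in[\kappa/2,\kappa]$. There $W\Ll^{1/2}\gtrsim\kappa^{(3-n)/2}$. Summing over dyadic $\kappa$, we obtain for $\Lambda_0\ge1$ and $3\le n\le m$
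\begin{equation}\label{eq:sizes}
\begin{gathered}
\|S_2\|\lesssim\Gamma K^{-1/4},\qquad\|\one_{\Lambda\ge\Lambda_0\eps^2}S_2\|\lesssim\Gamma\Lambda_0^{-1/4},\\
\|S_n\|=O(\sqrt\eps\,|\log\eps|),\qquad\|G\|=O(\eps^{3/8}).
\end{gathered}
\end{equation}
The last bound uses only $\Lambda\ge\kappa_2^2$. These bounds are linear in $\|U\|_+$. They hold in the normalized $H^1$ norm, after summation in $k$, and for differences of solutions.

Finally take $\kappa=\kappa_2$. On $\Ran\Pi_R$ we have $\NN>n_0/2$ or $\NN_s>m$, and in both cases $\NN^{s_0}W\gtrsim\eps^{-6}$. In \eqref{eq:resid} the commutator involves only $\TT$. Lemmas~\ref{lem:map} and~\ref{lem:nonlin} therefore give, uniformly on $I$,
\begin{equation}\label{eq:small}
\|\Pi_RU\|+\|\Ll^{-1/2}\RR\|=O(\eps^5).
\end{equation}

\section{Approximation of the law}\label{sec:approx}

Write $\varphi^\eps(x,v)=\varphi(\eps x,v)$ and $\iota\varphi=\eps^{3/2}\varphi^\eps$. The isometry $\iota$ extends to Fock spaces. We identify the Fock space over $\HH$ with $L^2(\gamma)$ by the Wiener chaos expansion.

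\begin{lem}\label{lem:L1}
Let $h\in\Ran\Pi$ have a real profile $H^\eps$ with $|H^\eps|\le C\la v\ra^2$. Then
\begin{equation}\label{eq:L1}
\|e^{\diamond h}\diamond F\|_{L^1(\pi)}\le2\|e^{2\sqrt\eps\NN}F\|,\qquad
\|e^{\diamond h}\diamond F\|_{L^1(\pi)}\lesssim\eps^{-3/2}\|e^{2\sqrt\eps\NN}\Ll^{-1/2}F\| .
\end{equation}
If moreover $H^\eps$ converges in $C^\infty$, and $\Xi$ is a polynomial in finitely many Fourier coordinates, then $(e^{\diamond h}\diamond\iota\Xi)\,\pi\simeq(H^\eps,\Xi)$.
\end{lem}

\begin{proof}
Let $h^\flat=\max(h,-\sqrt\eps/g)$, so that $e^{\diamond h^\flat}\pi=\Psi_\eps[H^\eps]$. We have $e^{\diamond h^\flat}\diamond F=e^{\diamond h^\flat}\tilde F$, where $\tilde F$ has chaos kernels $F_n/\prod_i(1+gh^\flat(z_i))$ relative to $\Psi_\eps[H^\eps]$. It suffices to check this for $F=e^{\diamond f}$, where it follows from \eqref{eq:dict}. Hence
\[
\|e^{\diamond h^\flat}\diamond F\|_{L^1(\pi)}\le\|\tilde F\|_{L^2(\Psi_\eps[H^\eps])}\le\|e^{\sqrt\eps\NN}F\| .
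\]
The norm $\|h-h^\flat\|$ is smaller than any power of $\eps$, and $\binom{n+i}i\le e^{2\sqrt\eps n}(C/\sqrt\eps)^i$. Therefore
\[
\|e^{\sqrt\eps\NN}(e^{\diamond(h-h^\flat)}-1)\diamond F\|=o(1)\|e^{2\sqrt\eps\NN}F\|,
\]
which proves the first bound.

For the second, write $F=\lambda F'+a^*(r^2aF')$ with $F'=\Ll^{-1}F$. By \eqref{eq:dict}, $a(z)$ has norm at most $2/g$ on $L^\infty$. By duality, $\|a^*b\|_{L^1}\le\frac2g\int\|b(z)\|_{L^1}\dd\mu$. Now use the first bound, the Cauchy--Schwarz inequality with $\int\la v\ra\dd\mu\lesssim\eps^{-3}$, and $\|\la v\ra^{-1/2}r\|\lesssim1$.

For the last claim, polarization reduces us to $\Xi=\varphi^{\diamond n}$, and we may replace $h$ with $h^\flat$. We have $\|\iota\varphi\|_{L^p(\mu)}\to0$ for $2<p<\infty$. The product formula for Poisson integrals then shows that, for $F=\iota\Xi$, the function $\tilde F$ differs from the Hermite polynomial $\Xi(Y^\eps)$ by $o(1)$ in $L^1(\Psi_\eps[H^\eps])$. The moments of $Y^\eps$ converge, so \eqref{eq:simeq} follows.
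\end{proof}

Let $U$ be given by Proposition~\ref{prop:exist}. Put $S'=S-h$, $e_j=(S')^{\diamond j}/j!$ and $J=\lceil|\log\eps|^2\rceil$. Since $e_{j-1}$ has degree at most $m(j-1)$, the bounds \eqref{eq:sizes} give $\|e_j\|\le(m\|S_2\|+o(1))\|e_{j-1}\|$ for $j\le J$. Increasing $K$, we may assume that
\begin{equation}\label{eq:ej}
\|e_j\|\le2^{-mj}\qquad(j\le J).
\end{equation}
Our approximate density is
\[
f_t=e^{\diamond h}\diamond e_{\le J}\diamond(1+G),\qquad e_{\le J}=\sum_{j\le J}e_j .
\]

\begin{prop}\label{prop:approx}
Uniformly in $t\in I$, the signed measure obtained by evolving $f_0\pi$ with the gas dynamics up to time $t$ differs from $f_t\pi$ by $o(1)$ in total variation. Moreover $\|f_t-e^{\diamond h}\diamond e_{\le J}\|_{L^1(\pi)}=o(1)$.
\end{prop}

\begin{proof}
The space $\FF$ is the tensor product of the Fock spaces of soft and non-soft legs. Wick multiplication by $e_j$ acts on the first factor only, and adding legs increases $\Ll$. Hence, if $F$ has at most $3m+2$ soft legs,
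\begin{equation}\label{eq:softprod}
\|\Ll^{-\sigma}(e_j\diamond F)\|\le J^C2^{-mj}\|\Ll^{-\sigma}F\|\qquad(\sigma=0,\tfrac12).
\end{equation}
With $F=G$, this gives the second claim, by \eqref{eq:sizes} and \eqref{eq:L1}.

Now use \eqref{eq:ansatz} with $h+\tau S'$ in place of $S$. The corresponding $\RR$ is a polynomial $\RR_0+\tau\RR_1+\tau^2\RR_2$. Summing the coefficients of $1,\tau,\dots,\tau^J$ gives the exact identity
\[
(\KK-\partial_t)f=e^{\diamond h}\diamond\big[e_{\le J}\diamond\RR-e_J\diamond(\RR_1+\RR_2)-e_{J-1}\diamond\RR_2\big].
\]
By \eqref{eq:ansatz}, each of $\RR,\RR_1,\RR_2$ has at most $3m+2$ soft legs. The estimates of Section~\ref{sec:nonlin} give $\|\Ll^{-1/2}\RR_l\|\le\eps^{-C}$ for $l=1,2$. All degrees in the bracket are $O(n_0)$. Thus \eqref{eq:small}, \eqref{eq:softprod} and \eqref{eq:L1} yield
\[
\int_I\|(\KK-\partial_t)f\|_{L^1(\pi)}\dd t=O\big(\eps^{-2}\eps^{-3/2}J^C(\eps^5+2^{-J}\eps^{-C})\big)=o(1).
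\]

The configurations with a given number of particles and bounded energy form an invariant set. On such a set, $\KK$ is a perturbation of free transport that is bounded on $L^1$, so Duhamel's formula holds for weak solutions. We conclude by the $L^1$ contraction property, exhausting the configuration space by these sets.
\end{proof}

\section{Hydrodynamic limit and fluctuations}\label{sec:limit}

\subsection{The cell problem}

For $n\ge2$, consider symmetric translation-invariant kernels $\chi_n$ on $(\R^3\times\R^3)^n$. Their Fourier transforms live on $\{\sum_i\xi_i=0\}$, and their norms are taken per unit volume. Let $\mathcal X$ be the space of sequences of such kernels whose Fourier transforms are functions, completed by $\chi_1=P^\perp\chi_1(v)$, with $\|\NN\Lambda^{1/2}\chi\|<\infty$. Since $|\xi|^{-2}$ is locally integrable, $\mathcal X$ is a Hilbert space of locally square-integrable kernels. As in Lemma~\ref{lem:two}(1), Hardy's inequality shows that $D$ is bounded on $\mathcal X$.

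For $\pp\in(\Ran P)^3$, let $\sigma_\pp=(x_1-x_2)\cdot(\pp(v_1')-\pp(v_1))$ and $j_\pp=P^\perp(v\cdot\pp)$. The cell problem is
\begin{equation}\label{eq:cell}
A\chi_\pp+D^*\Omega_\pp+j_\pp=0,\qquad\Omega_\pp=D\chi_\pp+\sigma_\pp,\qquad\chi_\pp\in\mathcal X .
\end{equation}
It defines the bilinear form $\mathsf a(\pp,\pp')=\la\Omega_\pp,\sigma_{\pp'}\ra-\la\chi_\pp,j_{\pp'}\ra$. Below, $\varphi$ and $\varphi'$ denote profiles that are trigonometric polynomials in $x$.

\begin{lem}\label{lem:flux}
\begin{enumerate}
\item The problem \eqref{eq:cell} has a unique solution, and $\mathsf a(\pp,\pp)=\|\Omega_\pp\|^2\gtrsim\|j_\pp\|^2$ for real $\pp$.
\item Let $X\in\{\NN\ge1\}$ and $h'\in\Ran\Pi$ depend on $\eps$ and on $t\in I$. Assume that the profile of $\Pi X$ converges weakly-$*$ in $L^\infty_tL^2$ to $Z$, and that the Fourier coefficients of the profile of $h'$ converge in $C_t\ell^1$ to those of $H'$. Set
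\[
\Omega=DX+\tfrac g2d_2(h'\otimes\Pi X+\Pi X\otimes h').
\]
Assume that for each $k$ and $n$, uniformly in time,
\begin{gather*}
\|\NN\Ll^{1/2}X^{[k]}\|=O(\sqrt\eps),\\
\big\|(1+\Lambda)^{-1/2}\one_{\NN=n}(1-\Pi)\big((\partial_t+A)X+D^*\Omega\big)^{[k]}\big\|=o(\sqrt\eps).
\end{gather*}
Then, weakly in the macroscopic time $\eps^2t$,
\begin{gather}
g\la(1-\Pi)X,A\varphi^\eps\ra-g\la\Omega,d_1\varphi^\eps\ra\to\tfrac12\la H'Z,P^\perp v\cdot\nabla\varphi\ra-\int_\T\mathsf a(\nabla Z,\nabla\varphi),\label{eq:flux}\\
g\eps\la\Omega,d_2(\varphi^\eps\otimes\varphi'^\eps+\varphi'^\eps\otimes\varphi^\eps)\ra\to\la P^\perp v\cdot\nabla Z,\varphi\varphi'\ra .\label{eq:noise}
\end{gather}
The same holds without time dependence, with $\lambda$ in place of $\partial_t$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: Energy identity.} Let $\chi$ solve \eqref{eq:cell} with $\pp$ real. In Fourier variables, $A$ is multiplication by $i\sum_lv_l\cdot\xi_l$. Pair the equation of degree $n$ with $\chi_n$, first in the velocities at fixed frequencies, and take real parts. The transport term disappears. Since $\sum_nD\chi_n$ converges, we may sum over $n$, which gives $\la\Omega_\pp,D\chi\ra+\la j_\pp,\chi\ra=0$. This is the identity $\mathsf a(\pp,\pp)=\|\Omega_\pp\|^2$.

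The equation of degree one is
\begin{equation}\label{eq:deg1}
\la\Omega_\pp,d_1\psi\ra=-\la j_\pp,\psi\ra\qquad\text{for polynomials }\psi(v).
\end{equation}
Taking $\psi=j_\pp$, which ranges over a finite-dimensional space, gives $\|j_\pp\|\lesssim\|\Omega_\pp\|$.

If $\pp=0$, then $D\chi=0$ and hence $A\chi=0$. For $n\ge2$ the function $\sum_lv_l\cdot\xi_l$ is almost everywhere nonzero, so $\chi_n=0$. Then $d_1\chi_1=0$, so $\chi_1=0$. This proves uniqueness.

\smallskip\noindent\emph{Step 2: Passage to the limit.} In the setting of (2), fix $k$ and integrate against a test function of the macroscopic time. The kernels $g\eps^{-2}(1-\Pi)X^{[k]}$ have bounded norm $\|\NN\Ll^{1/2}\cdot\|$ per unit volume. Pair them with a smooth compactly supported kernel. The squared dual norm of the latter is a Riemann sum, which converges to the corresponding integral because $\Ll^{-1}\lesssim1+(\eps^2+|\xi_1|^2)^{-1}$. A subsequence therefore converges in distributions to some $\mathsf X\in\mathcal X$. The limit is translation invariant, since a translation by $y$ multiplies the kernels by $e^{i\eps k\cdot y}$.

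Let $\pp=ik\hat Z(k)$. After multiplication by $g\eps^{-2}$, the terms $D\Pi X^{[k]}$ and $(1-\Pi)A\Pi X^{[k]}$ tend to $\sigma_\pp$ and $j_\pp$, and the time derivative tends to zero. For collision invariants $\psi,\psi'$ we have
\begin{equation}\label{eq:square}
d_2(\psi\otimes\psi'+\psi'\otimes\psi)=-d_1(\psi\psi').
\end{equation}
Thus $g\eps^{-2}\Omega^{[k]}$ tends weakly to $D\chi+\sigma_\pp$, where $\chi=\mathsf X-\frac12P^\perp\widehat{H'Z}(k)$. All the operators have finite range in space, so $\chi$ solves \eqref{eq:cell}. By uniqueness the whole family converges. The limit \eqref{eq:flux} now follows from the definition of $\mathsf a$, and \eqref{eq:noise} follows from \eqref{eq:square} and \eqref{eq:deg1}.

\smallskip\noindent\emph{Step 3: Existence.} Let $h$ have profile $e^{ik\cdot x}\psi(v)$, and let $U$ be given by Proposition~\ref{prop:lin}(2) with $R=(1-\Pi)\KK h$. The compactness argument of Step 2 applies to $X=h+U$ and $h'=0$. It produces a solution for $\pp=ik\psi$, and these vectors span $(\Ran P)^3$.
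\end{proof}

By uniqueness, $\mathsf a$ is invariant under $O(3)$. Writing $v^{(2)}$ for the second coordinate of $v$, we define
\begin{equation}\label{eq:nu}
\nu_1=\|\Omega_{(v^{(2)},0,0)}\|^2>0,\qquad\nu_2=\tfrac25\|\Omega_{((|v|^2-5)/2,0,0)}\|^2>0 .
\end{equation}
By parity, $\mathsf a$ does not couple $\nabla u$ with $\nabla\theta$. Of the three invariant bilinear forms in $\nabla u$, two integrate to zero on divergence-free fields. Hence
\[
\int_\T\mathsf a(\nabla Z,\nabla\varphi)=-\la Z,\mathcal D\varphi\ra\qquad\text{for }Z,\varphi\in\HH .
\]

\subsection{Limit of the profile}\label{sec:profile}

Let $H$ be a smooth solution of \eqref{eq:NSF} on $[0,T]$, with the coefficients \eqref{eq:nu}. Set
\[
\mathsf M=1+\sup_{t\le T}\sum_k(1+|k|)^2\|\hat H_t(k)\|,
\]
and take $K$ large depending on $\mathsf M$. Let $H_0^\eps\in\HH$ converge to $H_0$ in $C^\infty$. Removing the modes $|k|>\kappa_2/\eps$ changes $H_0^\eps$ by $o(\sqrt\eps)$, so we assume that they are absent. In the rest of the paper, the time argument of a profile is macroscopic.

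For each $l$, Proposition~\ref{prop:exist} applies with $\varpi(k)=(1+\delta|k|)^l$ if $\delta$ and $\eps$ are small. Thus $H^\eps$ is bounded in $H^1(0,1/K;C^l)$ for every $l$, and is precompact in $C_tC^\infty$. The function $\mathcal C=h_0+U$ satisfies, in degrees at most $n_0$,
\begin{equation}\label{eq:C}
(\partial_t+A)\mathcal C+D^*\Omega_{\mathcal C}=\mathsf R,\qquad\Omega_{\mathcal C}=D\mathcal C+gd_2(aS\diamond aS).
\end{equation}
By \eqref{eq:product} and \eqref{eq:sizes}, $\|\Omega_{\mathcal C}\|=O(\sqrt\eps)$, and replacing $aS\diamond aS$ with $h\otimes h$ costs $O(\eps)$. So Lemma~\ref{lem:flux}(2) applies with $X=\mathcal C$ and $h'=h$.

Let $\mathsf E=Pv\cdot\nabla$ be the acoustic operator on profiles. Pairing \eqref{eq:C} with $g\varphi^\eps$, and using $\|\Ll^{1/2}\varphi^\eps\|=O(\eps^{-1/2})$, we get
\begin{equation}\label{eq:onebody}
\partial_tH^\eps+\eps^{-1}\mathsf EH^\eps=F^\eps ,
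\end{equation}
where $\la F^\eps,\varphi\ra$ is the left side of \eqref{eq:flux}, up to $o(1)$. By Lemma~\ref{lem:map} and the bounds on $U$ and $\mathsf N(U)$, the function $F^\eps$ is bounded in $H^1(0,1/K;C^l)$ for every $l$.

The operator $\mathsf E$ is skew, with kernel $\HH\oplus\R|v|^2$. Its other eigenvalues are $\pm i\sqrt{5/3}\,|k|$, $k\ne0$. The spatial mean of $H^\eps$ is conserved by \eqref{eq:C}. Integrating by parts in Duhamel's formula for \eqref{eq:onebody}, we find that
\begin{equation}\label{eq:acoustic}
\text{the component of $H^\eps_t$ orthogonal to $\HH$ is $O(\eps)$ in every $C^l$.}
\end{equation}
By \eqref{eq:flux}, every limit point of $H^\eps$ solves \eqref{eq:NSFw}. Smooth solutions are unique, so $H^\eps\to H$ on $[0,\min(T,1/K)]$.

Now let $\zeta\in\HH$ be a trigonometric polynomial. Mark with a superscript $\zeta$ the objects built from the initial profile $H_0^\eps+g\sqrt\eps\,\zeta$, and write $h^\zeta-h=\iota Z^\eps$, so that $Z^\eps_0=\zeta$. Proposition~\ref{prop:exist} gives $\|U^\zeta-U\|_+=O(\eps)$. Hence $Z^\eps$ is precompact in $C_tC^\infty$, and $\|S_2^\zeta-S_2\|=O(\sqrt\eps)$.

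By the Lipschitz bounds in Lemma~\ref{lem:nonlin} and \eqref{eq:sizes}, Lemma~\ref{lem:flux}(2) applies to $X=(\mathcal C^\zeta-\mathcal C)/(g\sqrt\eps)$ and $h'=h+h^\zeta$. Subtract the two equations \eqref{eq:onebody} and divide by $g\sqrt\eps$. The singular term and conservation of the mean force every limit of $Z^\eps$ to lie in $\HH$. Testing with $\varphi\in\HH$, we conclude that
\begin{equation}\label{eq:Z}
Z^\eps\to Z,\qquad\partial_tZ=\mathcal A_tZ,\qquad Z_0=\zeta .
\end{equation}

\subsection{Limit of the pair correlation}

Let $a_\varphi=\int\iota\varphi(z)a(z)\dd\mu(z)$, and define a symmetric form on profiles by $c^\eps(\varphi,\varphi')=a_\varphi a_{\varphi'}S_2$. We also view $c^\eps$ as an operator and as a tensor. Its Hilbert--Schmidt norm is $\sqrt2\|S_2\|\le\frac12$. By \eqref{eq:sizes}, $c^\eps$ is precompact in the space of continuous functions of time with Hilbert--Schmidt values.

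\begin{lem}\label{lem:pair}
If $K$ is large, every limit point $c$ of $c^\eps$ takes values in $\HH\otimes\HH$ and solves \eqref{eq:cov}.
\end{lem}

\begin{proof}
\emph{Step 1: The equation with one leg removed.} Take $\kappa=\eps$. The leg removed by $a_\varphi$ has $r=O(\eps)$ and weight $\vartheta\ge c_\varphi\eps^{-1/2}$, so
\begin{equation}\label{eq:aphi}
\|\Ll^{\pm1/2}\one_{\NN\ge1}a_\varphi F\|\le C_\varphi\sqrt\eps\,\|\NN^{1/2}W\Ll^{\pm1/2}F\| .
\end{equation}
We claim that Lemma~\ref{lem:flux}(2) applies to $X=\one_{\NN\ge1}a_\varphi\mathcal C/(g\sqrt\eps)$ and $h'=2h$. The profile of $\Pi X$ is $c^\eps\varphi$, and the required bound on $X$ follows from \eqref{eq:aphi}.

To check the equation, apply $(1-\Pi)\one_{\NN\ge1}a_\varphi$ to \eqref{eq:C}. We must show that the following errors are $o(\eps)$ in each degree.
\begin{itemize}[leftmargin=2em]
\item The term $a_\varphi\mathsf R$ is $o(\eps)$, by \eqref{eq:aphi} and Lemma~\ref{lem:nonlin}.
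\item By \eqref{eq:product} and \eqref{eq:sizes}, $a_\varphi\Omega_{\mathcal C}$ differs from $Da_\varphi\mathcal C+gd_2(h\otimes a_\varphi S_2+a_\varphi S_2\otimes h)$ by $O(\eps^{3/2}|\log\eps|)$.
\item We have $[a_\varphi,A]=-\eps a_{v\cdot\nabla\varphi}$. The part of $\mathcal C$ of degree at least two is $S_2+o(1)$, and the contribution of $S_2$ lies in $\Ran\Pi$.
\item The term $[a_\varphi,D^*]\Omega_{\mathcal C}$ is $O(\eps^{3/2})$, since $\|d_1\iota\varphi\|=O(\eps)$ and $|\iota\varphi|\le C\eps^{3/2}\la v\ra^2$.
\end{itemize}
This proves the claim.

\smallskip\noindent\emph{Step 2: The limit equation.} Apply $\eps^{-2}a_\varphi a_{\varphi'}$ to the part of \eqref{eq:C} of degree two. The contribution of $\mathsf R$ is $o(1)$ by \eqref{eq:aphi}. We find that $\partial_tc^\eps(\varphi,\varphi')$ is, up to $o(1)$, the sum of three contributions. The first is the singular term $\eps^{-1}[c^\eps(\mathsf E\varphi,\varphi')+c^\eps(\varphi,\mathsf E\varphi')]$. The second consists of two fluxes of the form \eqref{eq:flux}, to which Step 1 applies. The third is minus the left side of \eqref{eq:noise} for $X=\mathcal C$.

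It follows that $c$ takes values in the kernel $\mathcal Z$ of $\mathsf E\otimes1+1\otimes\mathsf E$. Extend all pairings bilinearly to complex profiles. For $\varphi\otimes\varphi'\in\mathcal Z$ we obtain
\begin{equation}\label{eq:climit}
\begin{gathered}
\partial_tc(\varphi,\varphi')=\mathsf F(c\varphi',\varphi)+\mathsf F(c\varphi,\varphi')-\la v\cdot\nabla H,\varphi\varphi'\ra,\\
\mathsf F(Z,\varphi)=\la HZ,P^\perp v\cdot\nabla\varphi\ra-\int_\T\mathsf a(\nabla Z,\nabla\varphi).
\end{gathered}
\end{equation}
By the second equation in \eqref{eq:corr}, the value $c_0$ satisfies the same relation with $K$ in place of $\partial_t$.

\smallskip\noindent\emph{Step 3: Sound waves are uncorrelated.} The orthogonal complement of $\HH\otimes\HH$ in $\mathcal Z$ is spanned by products of two kinds. In the first, one factor is $|v|^2$ and the other lies in the kernel of $\mathsf E$. The source in \eqref{eq:climit} then vanishes, because the velocity fields involved are divergence free. In the second,
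\[
\varphi=e^{ik\cdot x}\big(\tfrac13|v|^2+b\,k\cdot v\big),\qquad\varphi'=e^{ik'\cdot x}\big(\tfrac13|v|^2-b\,k'\cdot v\big),\qquad|k|=|k'|,\quad b^2|k|^2=\tfrac53 .
\]
Let $l=k+k'$, so that $l\cdot k=l\cdot k'$, and let $\hat u,\hat\theta$ be the Fourier coefficients of the flow at $-l$. The source is a linear combination of
\[
\hat\theta\,l\cdot(k-k'),\qquad l\cdot\hat u,\qquad(l\cdot k)(k'\cdot\hat u)+(l\cdot k')(k\cdot\hat u)=(l\cdot k)(l\cdot\hat u).
\]
All three vanish.

Let $c'$ be the component of $c$ in this complement. For the products above, \eqref{eq:climit} involves only $c'$. Indeed $c\varphi=c'\varphi$ when $\varphi\perp\HH$, and $\mathsf F(\cdot,|v|^2)=0$. Test \eqref{eq:climit} with the truncation $c_N'$ of $c'$ to $|k|,|k'|\le N$. Since $\mathsf a(\pp,\pp)\gtrsim\|j_\pp\|^2$, Young's inequality gives
\[
\partial_t\|c'_N\|^2\le C_{\mathsf M}\|c'\|^2,\qquad K\|c'_N(0)\|^2\le C_{\mathsf M}\|c'(0)\|^2 .
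\]
For $K>C_{\mathsf M}$, letting $N\to\infty$ gives $c'(0)=0$, and then $c'=0$ by Gronwall's lemma. On $\HH\otimes\HH$, equation \eqref{eq:climit} is \eqref{eq:cov}.
\end{proof}

\subsection{Proof of Theorems~\ref{theo:law} and~\ref{theo:fluct}}\label{sec:proofs}

Both theorems follow from the next statement.

\begin{prop}\label{prop:prop}
Let $0\le t_0<t_1\le T$, and let $H^\eps_{t_0}\in\HH$ converge to $H_{t_0}$ in $C^\infty$. The evolution of laws under \eqref{eq:LL} from $t_0$ to $t_1$ induces a contraction $\mathcal P$ of $L^1(\gamma)$. Moreover there are $H^\eps_{t_1}\in\HH$, converging to $H_{t_1}$ in $C^\infty$, with the following property. If $\mathsf m^\eps\simeq(H^\eps_{t_0},\Xi)$, then the measure $\tilde{\mathsf m}^\eps$ obtained by evolving $\mathsf m^\eps$ for a time $(t_1-t_0)/\eps^2$ satisfies $\tilde{\mathsf m}^\eps\simeq(H^\eps_{t_1},\mathcal P\Xi)$.
\end{prop}

\begin{proof}
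The constant $K$ depends on the flow only through $\mathsf M$. By iteration we may therefore assume that $t_0=0$ and $t_1\le1/K$. We use the profile $H^\eps$ of Section~\ref{sec:profile}. By \eqref{eq:acoustic}, it can be replaced at time $t_1$ with its projection onto $\HH$. The conclusion does not involve $c^\eps$, so it suffices to prove it along subsequences for which $c^\eps\to c$.

Let $\zeta\in\HH$ be a trigonometric polynomial. By Proposition~\ref{prop:approx}, the density $f^\zeta$ at time $t/\eps^2$ equals, up to $o(1)$ in $L^1$,
\[
e^{\diamond h}\diamond\sum_{i\ge0}\sum_{j\le J}\frac1{i!}(\iota Z_t^\eps)^{\diamond i}\diamond e_j^\zeta .
\]
By \eqref{eq:ej}, the term $(i,j)$ of the sum has norm $\|e^{2\sqrt\eps\NN}\cdot\|$ at most $C^i2^{-mj/4}/\sqrt{i!}$, which is summable. By \eqref{eq:sizes}, \eqref{eq:Z} and Lemma~\ref{lem:pair}, its preimage under $\iota$ converges to the corresponding term of
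\[
\Xi^\zeta_t=\exp_\diamond\Big(Z_t+\tfrac12\sum_{l,l'}c_t(\varphi_l,\varphi_{l'})\,\varphi_l\diamond\varphi_{l'}\Big),
\]
where $(\varphi_l)$ is an orthonormal basis of $\HH$. Computing its Laplace transform shows that $\Xi_t^\zeta$ is the density of $\gamma_{Z_t,c_t}$. Approximating it by polynomials and using Lemma~\ref{lem:L1}, we get
\[
f^\zeta_{t/\eps^2}\,\pi\simeq(H^\eps_t,\Xi_t^\zeta)\qquad(0\le t\le t_1).
\]
By \eqref{eq:cov}, the Landau--Lifshitz evolution maps $\Xi_0^\zeta\gamma$ to $\Xi^\zeta_{t_1}\gamma$. Together with Proposition~\ref{prop:approx}, this proves the claim for $\Xi=\Xi_0^\zeta$, and then for linear combinations of these functions.

These combinations are dense in $L^1(\gamma)$. Indeed, $c_0$ has Hilbert--Schmidt norm less than one, so $\gamma_{0,c_0}$ is equivalent to $\gamma$. Suppose that a bounded function has zero integral against every $\gamma_{\zeta,c_0}$. By the Cameron--Martin formula, it is orthogonal in $L^2(\gamma_{0,c_0})$ to the exponentials of a dense set of linear functionals, so it vanishes. Both the gas dynamics and \eqref{eq:LL} contract total variation. The claim therefore extends to every $\Xi\in L^1(\gamma)$.
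\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:law}]
Take $\rho_0$ so large that Proposition~\ref{prop:lin} holds for $\rho\ge\rho_0$, and define $\nu_1,\nu_2$ by \eqref{eq:nu}. Apply Proposition~\ref{prop:prop} on $[0,t]$ to $\mathbf P_0^\eps\simeq(H_0,1)$. By \eqref{eq:cov}, $\mathcal P1$ is the density of $\gamma_{0,c_t}$ with $c_0=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:fluct}]
Let $t_1<\dots<t_l$, and let $\Phi_1,\dots,\Phi_l$ be cylinder functions. Apply Proposition~\ref{prop:prop} on the successive time intervals. This gives profiles $\tilde H^\eps_{t_i}$, fields $\tilde Y^\eps_{t_i}$ and operators $\mathcal P_i$. The relation $\simeq$ is preserved under multiplication by a cylinder function. By the Markov property,
\[
\mathbf E\prod_{i\le l}\Phi_i(\tilde Y^\eps_{t_i})\longrightarrow\int\Phi_l\,\mathcal P_l\big(\Phi_{l-1}\cdots\mathcal P_2(\Phi_1\mathcal P_11)\big)\dd\gamma=\mathbf E\prod_{i\le l}\Phi_i(Y_{t_i}).
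\]
The difference $Y^\eps_{t_i}(\varphi)-\tilde Y^\eps_{t_i}(\varphi)$ is deterministic. Both variables have the same limit law, by Theorem~\ref{theo:law}, so this difference tends to zero. This proves the theorem for trigonometric test functions.

For a smooth $\varphi$ with Fourier truncations $\varphi_N$, the variance of $Y^\eps_t(\varphi-\varphi_N)$ under $\Psi_\eps[H^\eps_t]$ tends to $\|\varphi-\varphi_N\|^2$. By Theorem~\ref{theo:law}, this variable is then small in $\mathbf P^\eps_t$-probability for large $N$, which completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BL} J.~Beltr\'an and C.~Landim, \emph{A lattice gas model for the incompressible Navier--Stokes equation}, Ann. Inst. H. Poincar\'e Probab. Statist. 44 (2008).

\bibitem{BEM} O.~Benois, R.~Esposito and R.~Marra, \emph{Equilibrium fluctuations for lattice gases}, Ann. Inst. H. Poincar\'e Probab. Statist. 39 (2003).

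\bibitem{BGSS1} T.~Bodineau, I.~Gallagher, L.~Saint-Raymond and S.~Simonella, \emph{Statistical dynamics of a hard sphere gas: fluctuating Boltzmann equation and large deviations}, Ann. of Math. 198 (2023).

\bibitem{BGSS2} T.~Bodineau, I.~Gallagher, L.~Saint-Raymond and S.~Simonella, \emph{Dynamics of dilute gases at equilibrium: from the atomistic description to fluctuating hydrodynamics}, arXiv:2210.11812.

\bibitem{Bony} J.-M.~Bony, \emph{Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann, en dimension 1 d'espace}, Journ\'ees \'Equations aux d\'eriv\'ees partielles (1987).

\bibitem{CC} C.~Cao and K.~Carrapatoso, \emph{Hydrodynamic limit for the non-cutoff Boltzmann equation}, arXiv preprint (2023).

\bibitem{CIP} C.~Cercignani, R.~Illner and M.~Pulvirenti, \emph{The Mathematical Theory of Dilute Gases}, Springer, 1994.

\bibitem{CY} C.-C.~Chang and H.-T.~Yau, \emph{Fluctuations of one-dimensional Ginzburg--Landau models in nonequilibrium}, Comm. Math. Phys. 145 (1992).

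\bibitem{DP} A.~De~Masi and E.~Presutti, \emph{Mathematical Methods for Hydrodynamic Limits}, Lecture Notes in Math. 1501, Springer, 1991.

\bibitem{DHM} Y.~Deng, Z.~Hani and X.~Ma, \emph{Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory}, arXiv:2503.01800.

\bibitem{DLSS} R.~Duan, S.~Liu, S.~Sakamoto and R.~M.~Strain, \emph{Global mild solutions of the Landau and non-cutoff Boltzmann equations}, Comm. Pure Appl. Math. 74 (2021).

\bibitem{EP} R.~S.~Ellis and M.~A.~Pinsky, \emph{The first and second fluid approximations to the linearized Boltzmann equation}, J. Math. Pures Appl. 54 (1975).

\bibitem{ED} M.~H.~Ernst and J.~R.~Dorfman, \emph{Nonanalytic dispersion relations for classical fluids. II}, J. Stat. Phys. 12 (1975).

\bibitem{EM} R.~Esposito and R.~Marra, \emph{On the derivation of the incompressible Navier--Stokes equation for Hamiltonian particle systems}, J. Stat. Phys. 74 (1994).

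\bibitem{EMY} R.~Esposito, R.~Marra and H.-T.~Yau, \emph{Navier--Stokes equations for stochastic particle systems on the lattice}, Comm. Math. Phys. 182 (1996).

\bibitem{Glimm} J.~Glimm, \emph{Solutions in the large for nonlinear hyperbolic systems of equations}, Comm. Pure Appl. Math. 18 (1965).

\bibitem{GMM} M.~Grillakis, M.~Machedon and D.~Margetis, \emph{Second-order corrections to mean field evolution of weakly interacting bosons. I}, Comm. Math. Phys. 294 (2010).

\bibitem{JM} M.~Jara and O.~Menezes, \emph{Non-equilibrium fluctuations of interacting particle systems}, arXiv:1810.09526.

\bibitem{Kaw} S.~Kawashima, \emph{The Boltzmann equation and thirteen moments}, Japan J. Appl. Math. 7 (1990).

\bibitem{KL} C.~Kipnis and C.~Landim, \emph{Scaling Limits of Interacting Particle Systems}, Springer, 1999.

\bibitem{KCD} T.~R.~Kirkpatrick, E.~G.~D.~Cohen and J.~R.~Dorfman, \emph{Fluctuations in a nonequilibrium steady state: basic equations}, Phys. Rev. A 26 (1982).

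\bibitem{LP} M.~Lachowicz and M.~Pulvirenti, \emph{A stochastic system of particles modelling the Euler equation}, Arch. Rational Mech. Anal. 109 (1990).

\bibitem{LL} L.~D.~Landau and E.~M.~Lifshitz, \emph{Fluid Mechanics}, Pergamon, 1959.

\bibitem{LY} C.~Landim and H.-T.~Yau, \emph{Fluctuation-dissipation equation of asymmetric simple exclusion processes}, Probab. Theory Related Fields 108 (1997).

\bibitem{LaPe} G.~Last and M.~Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2018.

\bibitem{OVY} S.~Olla, S.~R.~S.~Varadhan and H.-T.~Yau, \emph{Hydrodynamical limit for a Hamiltonian system with weak noise}, Comm. Math. Phys. 155 (1993).

\bibitem{PS1} M.~Pulvirenti and S.~Simonella, \emph{The Boltzmann--Grad limit of a hard sphere system: analysis of the correlation error}, Invent. Math. 207 (2017).

\bibitem{PS2} M.~Pulvirenti and S.~Simonella, \emph{Some considerations on the fluid-dynamical limit of particle systems}, arXiv:2609.18550.

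\bibitem{QY} J.~Quastel and H.-T.~Yau, \emph{Lattice gases, large deviations, and the incompressible Navier--Stokes equations}, Ann. of Math. 148 (1998).

\bibitem{Spohn} H.~Spohn, \emph{Large Scale Dynamics of Interacting Particles}, Springer, 1991.

\end{thebibliography}

\end{document}
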